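\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Subelliptic estimates without pseudoconvexity]{Complex tangential $CR$ manifolds and subelliptic estimates without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the subellipticity of the $\db$-Neumann problem on $(0,q)$-forms for all smooth domains on which the basic estimate of Morrey and Kohn holds in degrees $\geq q$, in particular for all $q$-convex domains. A subelliptic estimate holds if and only if the boundary has bounded order of complex tangential contact with $CR$ manifolds of $CR$ dimension at least $q$, and if and only if Kohn's algorithm terminates. Complex varieties are not the only obstruction: essentially pseudoconcave $CR$ manifolds occur as well. We construct a real analytic $2$-convex boundary in $\C^4$, of finite D'Angelo type, with no subelliptic estimate on $(0,2)$-forms.
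\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
This paper gives a geometric characterization of subellipticity for the Cauchy-Riemann complex on domains that need not be pseudoconvex. Let $\Omega=\{r<0\}$ be a bounded domain in $\C^n$ with smooth boundary $M$, and let $1\leq q\leq n-1$. We call $\Omega$ \emph{subelliptic in degree $q$} at $p\in M$ if there are a neighborhood $U$ of $p$ and constants $\epsilon,C>0$ such that
\begin{equation}\label{eq:sub}
\|u\|_\epsilon^2\leq C\,Q(u),\qquad Q(u)=\|\db u\|_0^2+\|\db^*u\|_0^2+\|u\|_0^2,\qquad\forall u\in\D^q(U).
\end{equation}
Here $\D^q(U)$ consists of the smooth $(0,q)$-forms on $\bar\Omega$ that are supported in $U$ and lie in the domain of $\db^*$. By \cite{KN}, this estimate gives local regularity up to the boundary.

Our only assumption is the \emph{basic estimate}: on forms of degree $\geq q$, the energy $Q$ controls all antiholomorphic derivatives. It holds when $M$ is \emph{$q$-convex} in the sense of Ho \cite{Ho91}, i.e. when the Levi form has nonnegative trace on every complex $q$-plane. Under this assumption we prove, in Theorem \ref{thm:main}, that \eqref{eq:sub} is equivalent to each of the following:
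\begin{itemize}
\item[-] Kohn's algorithm for $(0,q)$-forms terminates at $p$;
\item[-] there is a bound for the order to which small $CR$ manifolds of $CR$ dimension $\geq q$, approaching $p$, can be complex tangential to $M$.
\end{itemize}
For a real analytic $M$, the second condition says that near $p$ there is no complex tangential submanifold of $CR$ dimension $\geq q$.

Our starting point is the work of Altomani, Hill, Nacinovich and Porten \cite{AHNP}. Extending the \emph{essential pseudoconcavity} of \cite{HN}, they obtain subelliptic estimates for functions, in any $CR$ codimension, from trace conditions on the Levi forms and from brackets of Levi null vector fields. Their condition is sufficient, and is explicit at regular points. At a regular point of a hypersurface it reduces to strict pseudoconcavity \cite[Proposition 5.2]{AHNP}, so that for hypersurfaces the difficulty lies at the singular points. We restrict ourselves to hypersurfaces, but we treat all points and forms of higher degree, and our condition is also necessary.

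For pseudoconvex domains, \eqref{eq:sub} is governed by the order of contact with \emph{complex} varieties of dimension $q$. This is due to Kohn \cite{Ko79}, Diederich and Forn{\ae}ss \cite{DF}, and Catlin \cite{Ca83,Ca87}. Without pseudoconvexity, the case $\epsilon=\frac12$ was settled in \cite{Hor}. Sufficient conditions for smaller $\epsilon$ were given by Ho \cite{Ho85,Ho91}, using multipliers, and by Khanh and Zampieri \cite{KZ}, using weights. The closest earlier work is that of Pinton and Zampieri \cite{PZ}. They show that the termination of Kohn's algorithm implies \eqref{eq:sub} on $q$-convex domains. They also state that \eqref{eq:sub} holds on every real analytic $q$-convex boundary containing no complex manifold of dimension $q$.

We show in \S\ref{sec:ex} that this last statement is false. A $q$-convex boundary can contain a complex tangential $CR$ manifold of $CR$ dimension $q$ whose Levi forms are trace free but not zero. Thus the manifolds of \cite{HN} reappear as \emph{obstructions} to subellipticity. By Proposition \ref{pp:trace}, trace free Levi forms are the only source of new obstructions on $q$-convex boundaries. They disappear when $q$-convexity is strengthened by an arbitrarily small amount, and then the criterion by complex varieties is correct (Theorem \ref{thm:formal}). For pseudoconvex domains we recover in this way a form of Catlin's theorem, together with its equivalence with finite ideal type, a question discussed in \cite{DK}. Our method gives no effective value of $\epsilon$.

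In \S\ref{sec:basic} we derive Kohn's multiplier rules from the basic estimate alone. In \S\ref{sec:tang} we regard a smooth boundary as an analytic one over Robinson's field of asymptotic numbers, and find a complex tangential submanifold when the algorithm does not terminate. The converse occupies \S\ref{sec:compl} and \S\ref{sec:nec}. Catlin's proof of necessity uses holomorphic functions supplied by pseudoconvexity. We show instead that the complexification of a \emph{maximal} complex tangential submanifold stays outside $\Omega$. This gives a holomorphic peak function on a complex slice, and a Koszul complex carries the resulting obstruction from the slice to $\Omega$. Applications, including the tangential Cauchy-Riemann complex, are in \S\ref{sec:app}.

\section{The basic estimate and the multiplier ideal}\label{sec:basic}
Fix a smooth Hermitian metric on $\C^n$. Near $p$ choose an orthonormal frame $L_1,\dots,L_n$ of $(1,0)$ vector fields with $L_jr=0$ for $j<n$ and $L_nr>0$. We normalize $r$ so that $L_nr=1$ on $M$. Forms are written in the dual frame $\omega_1,\dots,\omega_n$, vector fields act on their coefficients, and $\iota_j$ is contraction with $\bar L_j$. The boundary condition in $\D^m(U)$ is $\iota_nu|_M=0$.

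Set $c_{jk}=\partial\db r(L_j,\bar L_k)$ for $j,k<n$, and let $\lambda_1\leq\dots\leq\lambda_{n-1}$ be the eigenvalues of this matrix on $M$. We write $\|\cdot\|=\|\cdot\|_0$ and $\|\bar Lu\|^2=\sum_{j=1}^n\|\bar L_ju\|^2$. The Morrey-Kohn-H\"ormander formula (\cite{Hor,FK}) reads
\begin{equation}\label{eq:MK}
Q(u)=\|\bar Lu\|^2+\int_M\sum_{j,k<n}c_{jk}\langle\iota_ju,\iota_ku\rangle\,dS+O\big(\|u\|^2+\|u\|\,\|\bar Lu\|\big),
\end{equation}
where $dr\,dS$ is the volume element along $M$.

\begin{defn}
We say that $\Omega$ satisfies $(B_q)$ at $p$ if, for some neighborhood $U$ of $p$ and some $C>0$,
\begin{equation}\label{eq:B}
\|\bar Lu\|^2\leq C\,Q(u),\qquad\forall u\in\D^m(U),\quad\forall m\geq q.
\end{equation}
We say that $M$ is \emph{$q$-convex} near $p$ if $\lambda_1+\dots+\lambda_q\geq0$ there.
\end{defn}

\begin{rmk}
By \eqref{eq:MK}, $q$-convexity implies $(B_q)$. More generally, $(B_q)$ holds if there is a smooth Hermitian matrix $\Upsilon$, with $0\leq\Upsilon<1$, such that $\lambda_1+\dots+\lambda_m\geq\operatorname{tr}(\Upsilon c)$ for $q\leq m<n$. This follows from the integration by parts in \cite{HR}; compare \cite[Lemma 2.5]{AHNP}.
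\end{rmk}

\begin{lem}\label{lm:eig}
If $(B_q)$ holds at $p$, then for some $C>0$
\begin{equation}\label{eq:eig}
\lambda_1\geq-C\lambda_q\quad\text{on a neighborhood of $p$ in $M$.}
\end{equation}
\end{lem}
\begin{proof}
We use test forms of the kind introduced in \cite{Hor}. By \eqref{eq:MK} and \eqref{eq:B}, the boundary integral is at least $-(1-c)\|\bar Lu\|^2-C\|u\|^2$, with $0<c<1$. Fix a point of $M\cap U$ and diagonalize the Levi form there by a constant unitary change of frame. There are holomorphic coordinates centered at this point, with $L_j=\partial/\partial z_j$ at $0$, in which
\[
(1+O(|z|))\,r=2\re z_n+\sum_{j<n}\lambda_j|z_j|^2+O(|z|^3).
\]
Put $a_j=\lambda_j$ if $\lambda_j<0$, and $a_j=-\eta<0$ otherwise. For $q\leq m<n$ and a cutoff function $\chi$, let
\[
u=\chi(\tau^{2/5}z)\exp\Big(\tau z_n+\tau\sum_{j<n}a_j|z_j|^2\Big)\,\bar\omega_1\wedge\dots\wedge\bar\omega_m.
\]
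As $\tau\to\infty$, Gaussian integration gives
\[
\frac{\int_M|u|^2dS}{\tau\|u\|^2}\to1,\qquad
\frac{\|\bar Lu\|^2}{\tau\|u\|^2}\to\sum_{j<n}\frac{a_j^2}{\lambda_j-2a_j}.
\]
Letting $\eta\to0$, we get $\lambda_1+\dots+\lambda_m\geq-(1-c)\sum_{\lambda_j<0}|\lambda_j|$. This is impossible if $m$ is the number of negative eigenvalues, so that number is less than $q$. Then $m=q$ gives $q\lambda_q\geq c\sum_{\lambda_j<0}|\lambda_j|$.
\end{proof}

\begin{lem}\label{lm:up}
If $(B_q)$ holds at $p$, subellipticity in degree $q$ implies subellipticity in all degrees $m\geq q$.
\end{lem}
\begin{proof}
If $u\in\D^{m+1}(U)$, then $\iota_ju\in\D^m(U)$ for all $j$. Since $\db^*\iota_j+\iota_j\db^*$ has order zero, \eqref{eq:B} gives $Q(\iota_ju)\lesssim Q(u)$. The statement follows by induction.
\end{proof}

\begin{defn}[Kohn \cite{Ko79}]
Let $\I_q(p)$ be the smallest ideal $\I$ of germs of smooth complex valued functions at $p$ such that
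\begin{enumerate}
\item $r\in\I$;
\item if $f\in\I$ and $|g|^N\leq|f|$ near $p$ for some $N$, then $g\in\I$;
\item $\I$ contains the minors of order $n-q$ of every matrix whose rows are among the $(c_{jk})_{j<n}$, for $k<n$, and the $(L_jf)_{j<n}$, for $f\in\I$.
\end{enumerate}
\emph{Kohn's algorithm terminates} at $p$ if $1\in\I_q(p)$.
\end{defn}
This ideal is closed under conjugation. It does not depend on $r$ or on the basis $L_1,\dots,L_{n-1}$ of $\ker\partial r$.

The next statement is due to Kohn for pseudoconvex domains; for $q$-convex ones see \cite{Ho91,PZ}. The proof below needs no sign in \eqref{eq:MK}.

\begin{prop}\label{pp:suff}
If $(B_q)$ holds at $p$ and $1\in\I_q(p)$, then $\Omega$ is subelliptic in degree $q$ at $p$.
\end{prop}
\begin{proof}
Let $\rho=-r$. Throughout, $u\in\D^q(U)$ and $Q(u)\leq1$, so that $\|\bar Lu\|\lesssim1$. Recall that
\begin{equation}\label{eq:dir}
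\|v\|_1\lesssim\|\bar Lv\|+\|v\|\qquad\text{for $v\in H^1_0(\Omega)$ supported in $U$.}
\end{equation}
We apply this to $\iota_nu$ and to $\rho u$. Put $T=\sum_{j<n}L_j\iota_j$. Hardy's inequality and the formula $\db^*u=-Tu-L_n\iota_nu+O(|u|)$ give
\[
\|\rho^{-1}\iota_nu\|+\|Tu\|+\|\rho\nabla u\|\lesssim1.
\]
For $j<n$, the fields $L_j,\bar L_j$ commute with functions of $\rho$ and can be integrated by parts without boundary terms. Doing so twice, we obtain an analogue of \cite[Lemma 1.8]{AHNP}:
\begin{equation}\label{eq:half}
\|\rho^{1/2}L_ju\|^2=\|\rho^{1/2}\bar L_ju\|^2+O\big(\|u\|\,\|\rho\nabla u\|+\|u\|^2\big)\lesssim1.
\end{equation}

Call a germ $f$ a \emph{multiplier} if $\|\rho^{-\epsilon}fu\|\lesssim1$ for some $U$ and some $0<\epsilon<\frac12$. Call a row $\sigma=(\sigma_j)_{j<n}$ a multiplier if the same holds for $\iota_\sigma u=\sum\sigma_j\iota_ju$. The scalar multipliers form an ideal containing $r$. It has property (2), because $|g|^N\leq|f|$ implies $\rho^{-\epsilon/N}|g|\leq1+\rho^{-\epsilon}|f|$. We check (3) in three steps.

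Let $f$ be a multiplier, $\sigma_j=L_jf$, and $w=\iota_\sigma u=T(fu)-fTu$. One integration by parts gives
\[
(w|\rho^{-\epsilon}w)_0\lesssim\|\rho^{-\epsilon}fu\|\,\big(\|\bar Lu\|+\|u\|+\|Tu\|\big)\lesssim1.
\]
Hence $\sigma$ is a multiplier.

Next let $w=\sum_jc_{jk}\iota_ju$. We have $[L_j,\bar L_k]\equiv a\,c_{jk}(L_n-\bar L_n)$ modulo the $L_i,\bar L_i$ with $i<n$, for a real function $a$ without zeros. Therefore
\[
T\bar L_ku-\bar L_kTu=a\,L_nw+E,\qquad\|\rho^{1/2}E\|\lesssim1.
\]
Take the scalar product with $a^{-1}\rho^{1/2}w$. On the left, we integrate the outer derivatives by parts and use \eqref{eq:half}; the result is $O(1)$. On the right,
\[
(L_nw|\rho^{1/2}w)_0=\frac12\int_\Omega(L_nr)\,\rho^{-1/2}|w|^2+O(1).
\]
Thus the rows of the Levi matrix are multipliers, with $\epsilon=\frac14$.

Finally, let $\Delta$ be a maximal minor of multiplier rows $\sigma^1,\dots,\sigma^{n-q}$. By Cramer's rule each $\Delta\iota_j$, for $j<n$, is a combination of the $\iota_{\sigma^i}$ and of the $q-1$ contractions corresponding to the omitted columns. Since contractions anticommute,
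\[
|\Delta^q\iota_{j_1}\cdots\iota_{j_q}u|\lesssim\sum\nolimits_i|\iota_{\sigma^i}u|\qquad\text{for }j_1,\dots,j_q<n.
\]
Together with the bound for $\iota_nu$, this shows that $\Delta^q$, and so $\Delta$, is a multiplier.

It follows that $1$ is a multiplier. Applying \eqref{eq:dir} to $\rho^{1-\epsilon}u$, we get $\|\rho^{1-\epsilon}\nabla u\|\lesssim1$. We conclude, as in \cite{St}, by the standard inequality $\|u\|_\epsilon\lesssim\|\rho^{1-\epsilon}\nabla u\|+\|u\|$.
\end{proof}

\section{Complex tangential submanifolds}\label{sec:tang}
\subsection{The order of contact}
A submanifold $S$ is \emph{complex tangential} to $M$ if the pullbacks of $r$ and $\partial r$ to $S$ vanish. This means that $S\subset M$ and that $TS$ lies in the complex tangent bundle of $M$. As in \cite{Ca83}, we measure contact by families of shrinking manifolds.

\begin{defn}\label{df:type}
Let $B$ be the closed unit ball of $\R^s$. A \emph{$q$-family of dimension $s$} at $p$ is a sequence of smooth maps $\gamma_k:B\to\C^n$, with positive numbers $t_k\to0$, such that
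\begin{enumerate}
\item $\gamma_k(0)\to p$, and $t_k^{-1}(\gamma_k-\gamma_k(0))$ converges in $\mathcal C^\infty(B)$ to a linear isometric embedding;
\item every tangent space of $\gamma_k(B)$ contains a complex $q$-plane.
\end{enumerate}
It has \emph{contact of order $N$} if
\[
\sup\nolimits_B\big(|r\circ\gamma_k|+|\gamma_k^*\partial r|\big)=O(t_k^N).
\]
The \emph{tangential $q$-type} $\tau_q(p)$ is the supremum of these orders, over all $q$-families of all dimensions.
\end{defn}

\subsection{Asymptotic models}
Fix a sequence $t_k\to0$, with $0<t_k\leq\frac12$, and a free ultrafilter on $\mathbb N$. ``Almost all $k$'' refers to this ultrafilter. Consider the real sequences with $|a_k|\leq t_k^{-N}$ for some $N$ and almost all $k$. Such a sequence is \emph{negligible} if, for each $N$, we have $|a_k|\leq t_k^N$ for almost all $k$. The quotient by the negligible sequences is Robinson's field $\F$. It is real closed, and it is complete for a non-archimedean valuation that defines its order topology (\cite{LR,Lu}). We put $t=[t_k]$ and $\K=\F[i]$. Absolute values and norms will take their values in $\F$.

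A power series $\sum a_\alpha\xi^\alpha$ over $\F$ or $\K$ converges near $0$ exactly when $|a_\alpha|\leq t^{-C(1+|\alpha|)}$ for some integer $C$. This defines \emph{analytic} germs on $\F^s$ and \emph{holomorphic} germs on $\K^\nu$. The implicit function theorem, the constant rank theorem and the Frobenius theorem hold for them, as over any complete valued field of characteristic zero \cite{Bou}.

Call a sequence of smooth functions $f_k$, defined on balls $|\xi-x_k|\leq t_k^C$, \emph{moderate} if
\[
\sup|\partial^\alpha f_k|=O\big(t_k^{-C(1+|\alpha|)}\big)\qquad\text{for every $\alpha$.}
\]
Its Taylor coefficients at $x_k$ define an analytic germ $f$ at $x=[x_k]$.

\begin{lem}\label{lm:dict}
Every analytic \textup(resp. holomorphic\textup) germ comes from a moderate sequence of analytic \textup(resp. holomorphic\textup) functions. Passing to the germ commutes with algebraic operations, derivatives and compositions. Moreover, $f([\xi_k])=[f_k(\xi_k)]$ if $|\xi_k-x_k|\leq t_k^{C+1}$.
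\end{lem}
\begin{proof}
Choose representatives of the coefficients with $|a_{\alpha,k}|\leq2t_k^{-C(1+|\alpha|)}$ for all $k$, and sum the series for each $k$. This proves the first claim. The others follow from the rules of differentiation and from Taylor's formula, whose remainder of order $N$ is $O(t_k^{N-C})$.
\end{proof}

Thus inequalities pass from moderate sequences to their germs. Conversely, an inequality between germs on a small closed ball holds for their representatives up to a uniform negligible error, as one sees by testing it where the error is largest. Also, countably many statements, each true for almost all $k$, are all eventually true along one subsequence.

If $x_k\to p$ along the ultrafilter, the constant sequence $r$ defines an analytic germ at $x=[x_k]\in\K^n$, which we still denote by $r$. When $r(x)=0$, we call the germ $\{r=0\}$ a \emph{model} of $M$ at $p$. Its germs at nearby points are again models.

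An analytic $CR$ submanifold $S$ of $\K^n$ is generic in a complex submanifold $Y$, its \emph{complexification}. Indeed, the holomorphic extension of a parametrization of $S$ has constant rank, and $Y$ is its image.

\begin{lem}\label{lm:real}
Let $\gamma=F\circ\gamma^0$, where $\gamma^0:(\F^s,0)\to(\K^\nu,0)$ is analytic, $F:(\K^\nu,0)\to(\K^n,x)$ is holomorphic, and $s-\nu\geq q$. Assume that there are $\eta>0$ and $a\in\F^s$, both arbitrarily small, with
\[
|d\gamma(a)v|\geq\eta|v|\quad\forall v,\qquad
|r\circ\gamma|+|\gamma^*\partial r|\leq\eta^{3N}\quad\text{on }|\xi-a|\leq2\eta^2.
\]
Then there is a $q$-family of dimension $s$ with contact of order $N$.
\end{lem}
\begin{proof}
Take moderate representatives $\gamma_k=F_k\circ\gamma_k^0$, with $F_k$ holomorphic. Choose linear maps $\Lambda_k$, of norm at most $2/\eta_k$, such that $d\gamma_k(a_k)\Lambda_k$ is isometric. Consider
\[
B\ni\xi\mapsto\gamma_k(a_k+\eta_k^3\Lambda_k\xi),
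\]
with scale $\eta_k^3$. After division by this scale, the derivatives of order $j\geq2$ are $O(t_k^{-C(1+j)}\eta_k^{2j-3})$. They tend to zero if $\eta<t^{3C+1}$. The complex span of each tangent space has dimension at most $\nu$, so the tangent space contains a complex plane of dimension $s-\nu$. A subsequence is the required family.
\end{proof}

\begin{lem}\label{lm:model}
For each $s$, the following are equivalent.
\begin{enumerate}
\item There are $q$-families of dimension $s$ at $p$ with contact of arbitrarily high order.
\item Some model of $M$ at $p$ contains an analytic complex tangential $CR$ submanifold of dimension $s$ and $CR$ dimension $\geq q$.
\end{enumerate}
\end{lem}
\begin{proof}
Lemma \ref{lm:real}, with $a=0$, shows that (2) implies (1). Given (1), a diagonal choice yields one family $(\gamma_k,t_k)$ having contact of every order. The sequence $\gamma_k(\xi/t_k)$ is moderate. Its germ $\gamma$ is an immersion with $r\circ\gamma=0$ and $\gamma^*\partial r=0$, and the complex rank of $d\gamma$ is at most $s-q$. Near a point where this rank is maximal, the image of $\gamma$ is as in (2).
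\end{proof}

\subsection{The zeros of the multiplier ideal}
The next statement needs no assumption on the Levi form. The last step of its proof is taken from \cite{DF}.

\begin{prop}\label{pp:ideal}
If $1\notin\I_q(p)$, then $\tau_q(p)=\infty$. If moreover $M$ is real analytic, every neighborhood of $p$ contains a real analytic complex tangential $CR$ submanifold of $CR$ dimension $\geq q$.
\end{prop}
\begin{proof}
Write $\I=\I_q(p)$. Let $h$ be the largest integer for which there are real $g_1,\dots,g_h\in\I$ having a Jacobian minor $\Delta\notin\I$ of order $h$. We have $h\geq1$, as $r\in\I$. Number the real coordinates so that $\Delta$ involves $\xi_1,\dots,\xi_h$, and define vector fields by
\[
D_af=\det\frac{\partial(g_1,\dots,g_h,f)}{\partial(\xi_1,\dots,\xi_h,\xi_a)},\qquad h<a\leq2n.
\]
They annihilate the $g_i$ and are independent where $\Delta\neq0$. By the maximality of $h$, they map $\I$ into itself.

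Let $A$ be the matrix with rows $(c_{jk})_j$ and $(L_jg_i)_j$. List in a sequence $f_1,f_2,\dots$ the functions $r$ and $g_i$, the minors of order $n-q$ of $A$, and all their iterated $D_a$-derivatives. These belong to $\I$, while $\Delta$ does not. By property (2) of $\I$, there are points $x_k\to p$ with
\[
|f_1(x_k)|^2+\dots+|f_k(x_k)|^2<|\Delta(x_k)|^{2k}.
\]
If $\Delta(p)=0$, take $t_k=|\Delta(x_k)|$. Otherwise take instead $x_k=p$ and any $t_k\to0$, recalling that the elements of $\I$ vanish at $p$. In both cases $\Delta(x)\neq0$ and $f_j(x)=0$ in $\K$, for all $j$.

Hence $V=\{g_1=\dots=g_h=0\}$ is an analytic manifold through $x$, and the $D_a$ are a frame of $TV$. The function $r$ and the minors of order $n-q$ of $A$, restricted to $V$, vanish to infinite order at $x$. So they vanish on $V$. Thus $V$ lies in the model, and $\mathcal N=\ker A$ has dimension at least $q$ at each point of $V$. The elements of $\mathcal N$ lie in the kernel of the Levi form, and their real and imaginary parts are tangent to $V$.

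Move to a point of $V$ near which both $\mathcal N$ and the Lie algebra $\mathfrak L$ generated by the sections of $\re\mathcal N$ have constant rank. Let $\theta$ be the pullback of $i\partial r$ to $V$. If $X$ is a section of $\re\mathcal N$ and $\theta(X')=0$, then $\theta([X,X'])=-d\theta(X,X')=0$. Therefore $\theta$ annihilates $\mathfrak L$. A leaf of $\mathfrak L$ is complex tangential, and near a generic point it is a $CR$ manifold of $CR$ dimension $\geq q$. By Lemma \ref{lm:model}, $\tau_q(p)=\infty$.

If $M$ is real analytic, take $r$ and the basis $L_1,\dots,L_{n-1}$ analytic, and replace $\I$ by the ideal of its analytic elements. This ideal has finitely many generators. On a fixed neighborhood of $p$, their $D_a$-derivatives, and hence all the $f_j$, are combinations of them. By the {\L}ojasiewicz inequality and property (2), $\Delta$ does not vanish identically on the germ of their common zeros. So there are points of $\C^n$, arbitrarily near $p$, where $\Delta\neq0$ and all $f_j$ vanish. At these points the argument above applies over $\R$.
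\end{proof}

\section{The complexification of a maximal complex tangential submanifold}\label{sec:compl}
In this section we assume \eqref{eq:eig} and $\tau_q(p)=\infty$. Let $s$ be the \emph{largest} dimension for which the conditions of Lemma \ref{lm:model} hold. Let $S$ be a corresponding submanifold of a model, $m\geq q$ its $CR$ dimension, and $Y$ its complexification. For real analytic pseudoconvex boundaries, the results of \cite{DF,BF} place the complexification of a minimal complex tangential manifold inside the boundary. This is false here, and we prove a substitute.

Take analytic coordinates $(x,y)\in\F^s\times\F^d$ on $Y$, with $S=\{y=0\}$. Along $S$, the form $\partial r$ vanishes on $TS$ and hence on $TY$. Thus
\[
R=r|_Y=\sum\nolimits_{|\alpha|\geq2}R_\alpha(x)y^\alpha.
\]

\begin{lem}\label{lm:gen}
There is a point $x_0\in S$ at which the ring of analytic germs in $x$ contains a real closed field $K$ with $R_\alpha\in K$ for all $\alpha$.
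\end{lem}
\begin{proof}
The $R_\alpha$ converge on a common polydisc, and $\mathbb Q[R_\alpha]$ is countable. By Baire's theorem there is a point $x_0$ at which no nonzero element of this ring vanishes. Let $K$ consist of the germs at $x_0$ that are algebraic over $\mathbb Q(R_\alpha)$. It is a field, and evaluation at $x_0$ embeds it in $\F$. Simple roots lift to germs by the implicit function theorem. So the image of $K$ is algebraically closed in $\F$, and is therefore real closed.
\end{proof}

Each nonzero element of $K$ has a constant sign near $x_0$. We shall use Tarski's elimination of quantifiers, and the fact that the Puiseux series over $K$ form a real closed field (see \cite{BPR}).

A polynomial arc $y\in\sigma K[\sigma]^d$ is an analytic function of $(x,\sigma)$ near $(x_0,0)$. We write $\Phi(x,\sigma)$ for the point of $Y$ with coordinates $(x,y(x,\sigma))$, and $S_\sigma$ for the image of $\Phi(\cdot,\sigma)$. For small $\sigma\in\F$, this is a generic submanifold of $Y$ of $CR$ dimension $m$. Below, $O$ and $o$ refer to $\sigma\to0$ in $\F$. For analytic functions of $(x,\sigma)$ they express divisibility by a power of $\sigma$, so they are preserved by $\partial_x$ and $\sigma\partial_\sigma$.

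\begin{prop}\label{pp:pos}
There are an integer $N$ and a positive $c\in\F$ such that
\begin{equation}\label{eq:pos}
R(x,y)\geq c|y|^N\qquad\text{near $(x_0,0)$.}
\end{equation}
\end{prop}
\begin{proof}
We may assume $d>0$. Let $Z$ be a bounded $(1,0)$ vector and $e_1,\dots,e_q$ orthonormal $(1,0)$ vectors, at a point of $\C^n$ near $p$. Project them to the complex tangent space at the nearest point of $M$. Then \eqref{eq:eig} and the minimax principle give
\begin{equation}\label{eq:levi}
\partial\db r(Z,\bar Z)\geq-C\Big(\sum|\partial\db r(e_i,\bar e_j)|+|r|+|\partial r(Z)|+\sum|\partial r(e_i)|\Big).
\end{equation}
By Lemma \ref{lm:dict} this also holds over $\F$. For vectors tangent to $Y$ it is an inequality for $R$.

For $N\geq2$ let $P_N=\sum_{|\alpha|\leq N}R_\alpha y^\alpha\in K[y]$. Over the field of Puiseux series in $\varrho$, choose a point $y(\varrho)$ minimizing $P_N$ on the sphere $|y|=\varrho$. For some integer $\mu$ we have $\varrho=\sigma^\mu$ and $y=\varrho\,b(\sigma)$, with $b\in K[[\sigma]]^d$ and $|b|=1$. Write
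\[
P_N(y(\varrho))=a\varrho^\beta+\text{higher order terms},\qquad 0\neq a\in K,\quad\beta\geq2,
\]
or put $\beta=\infty$ if the minimum is zero. At $y(\varrho)$ the gradient of $P_N$ is radial. Hence its length is $|\frac{d}{d\varrho}P_N(y(\varrho))|=O(\varrho^{\beta-1})$.

Replace $b$ by its Taylor polynomial of degree $\mu N$ and form $\Phi$. With $\beta'=\min(\beta,N)$, we obtain
\begin{equation}\label{eq:arc}
R\circ\Phi=O(\varrho^{\beta'}),\qquad (dR)\circ\Phi=O(\varrho^{\beta'-1}),
\end{equation}
where the bound for $\partial_xR$ follows by differentiating the first relation. If $\beta\leq N$, we also have $R\circ\Phi=a\varrho^\beta+o(\varrho^\beta)$.

\emph{We have $\beta\leq N$ for some $N$.} Otherwise, for every $N$, both $r\circ\Phi$ and $\Phi^*\partial r$ are $O(\varrho^{N-1})$. At $(x_0,\sigma)$, with $\sigma>0$ small, $d\Phi$ is bounded below by a positive multiple of $\sigma^{\mu-1}$, and hence by $\varrho$. Lemma \ref{lm:real}, with $\eta=\varrho$, then gives $q$-families of dimension $s+1$ with contact of arbitrarily high order. This contradicts the choice of $s$.

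\emph{If $\beta\leq N$, then $a>0$.} Use $(x,\varrho)$ as parameters, and let $H$ be the real Hessian of $R$ in holomorphic coordinates on $Y$. The derivatives of $\Phi$ of order one and two are bounded, except for $\partial_\varrho^2\Phi=o(1/\varrho)$. From
\[
H(\partial_i\Phi,\partial_j\Phi)=\partial_i\partial_j(R\circ\Phi)-dR(\partial_i\partial_j\Phi)
\]
and \eqref{eq:arc}, we get
\[
H(\partial_\varrho\Phi,\partial_\varrho\Phi)=a\beta(\beta-1)\varrho^{\beta-2}+o(\varrho^{\beta-2}),
\]
while all other entries are $O(\varrho^{\beta-1})$. Recall that $4\partial\db R(Z,\bar Z)=H(X,X)+H(JX,JX)$ for $Z=\frac12(X-iJX)$. In particular, $\partial\db R=O(\varrho^{\beta-1})$ on $T^{1,0}S_\sigma$.

Since $S_\sigma$ is generic, $\partial_\varrho\Phi=X_1+JX_2$ with bounded $X_1,X_2\in TS_\sigma$. Take $X=\partial_\varrho\Phi-X_1$, so that $JX=-X_2$. Then
\[
4\partial\db R(Z,\bar Z)=a\beta(\beta-1)\varrho^{\beta-2}+o(\varrho^{\beta-2}).
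\]
If we choose the $e_i$ in $T^{1,0}S_\sigma$, the right hand side of \eqref{eq:levi} is $O(\varrho^{\beta-1})$. Hence $a>0$.

For this $N$ there is therefore a positive $a'\in K$ such that
\begin{equation}\label{eq:PN}
P_N(y)\geq a'|y|^N\qquad\text{for }|y|\leq a'.
\end{equation}
This statement is equivalent to a Boolean combination of sign conditions on finitely many elements of $K$. So it remains true over $\F$ after evaluation at any $x$ near $x_0$. As $R-P_N=O(|y|^{N+1})$, we obtain \eqref{eq:pos}.
\end{proof}

For $q$-convex boundaries we can also describe $S$.

\begin{prop}\label{pp:trace}
Assume that, for some $0<\vartheta\leq1$,
\begin{equation}\label{eq:theta}
\lambda_1+\dots+\lambda_{q-1}+\vartheta\lambda_q\geq0\qquad\text{near $p$.}
\end{equation}
Then, near $x_0$, either $S$ is foliated by complex manifolds of dimension $m$, or else $\vartheta=1$, $m=q\geq2$, and all Levi forms of $S$ are trace free.
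\end{prop}
\begin{proof}
As for \eqref{eq:levi}, orthonormal $(1,0)$ vectors $e_i$ tangent to $Y$ satisfy
\begin{equation}\label{eq:theta2}
\sum_{i<q}\partial\db R(e_i,\bar e_i)+\vartheta\,\partial\db R(e_q,\bar e_q)\geq-C\Big(|R|+\sum|\partial R(e_i)|\Big).
\end{equation}
Let $\ell$ be one of the functions $\pm y_1,\dots,\pm y_d$. Over the Puiseux series in $\varrho$, minimize $P_N-\varrho\ell$ on the ball $|y|\leq a'$. By \eqref{eq:PN}, a minimum point satisfies $a'|y|^N\leq P_N(y)\leq\varrho\ell(y)$. So it is infinitesimal, $P_N(y)$ and $|y|^N$ are $o(\varrho)$, and $d_yP_N=\varrho\,d\ell$ there. After truncating this arc at a high order, we have
\[
R\circ\Phi=o(\varrho),\qquad(d_yR)\circ\Phi=\varrho\,d\ell+o(\varrho).
\]
Expand $R$ in powers of $y-y(x,\sigma)$. On $T^{1,0}S_\sigma$ we find $\partial R=o(\varrho)$ and $\partial\db R=\varrho\,\partial\db\ell+o(\varrho)$. Divide \eqref{eq:theta2} by $\varrho$ and let $\sigma\to0$. Using both signs of $\ell$, we see that every Levi form $\mathcal L$ of $S$ satisfies
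\[
\sum\nolimits_{i<q}\mathcal L(e_i,\bar e_i)+\vartheta\mathcal L(e_q,\bar e_q)=0
\]
for all orthonormal $e_1,\dots,e_q\in T^{1,0}S$. Take for the $e_i$ eigenvectors of $\mathcal L$, in all possible ways. If $\vartheta<1$, or $m>q$, or $q=1$, it follows that $\mathcal L=0$, and the Frobenius theorem applies. In the remaining case the identity says that $\operatorname{tr}\mathcal L=0$.
\end{proof}

\section{The characterization of subellipticity}\label{sec:nec}
We first prove a necessary condition that is valid for every smooth domain.

\begin{thm}\label{thm:nec}
Assume that a model of $M$ at $p$ contains an analytic complex tangential $CR$ submanifold $S$, of $CR$ dimension $m$, whose complexification $Y$ satisfies \eqref{eq:pos}. Then $\Omega$ fails to be subelliptic at $p$ in some degree $\geq m$.
\end{thm}

We argue by contradiction, assuming subellipticity in all degrees $\geq m$. The first step uses finite propagation speed, in the manner of \cite{CGT}.

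\begin{lem}\label{lm:hom}
For small $\eta>0$ there are linear operators $H_\eta$ and $K_\eta$, of degrees $-1$ and $0$, with the following properties. If $F$ is a smooth form on $\bar\Omega$, of degree $\geq m$ and supported in a fixed small neighborhood of $p$, then
\begin{equation}\label{eq:hom}
F=\db H_\eta F+H_\eta\db F+K_\eta F.
\end{equation}
The supports of $H_\eta F$ and $K_\eta F$ lie within distance $C\eta$ of that of $F$, and for every $l$
\begin{equation}\label{eq:homest}
\|K_\eta F\|_l\leq C_l\,\eta^{-C_l}\|F\|_0,\qquad\|H_\eta F\|_l\leq C_l\,\eta^{-C_l}\|F\|_{l+1}.
\end{equation}
\end{lem}
\begin{proof}
The operator $D=\db+\db^*$ is self-adjoint, and $\Box=D^2$. Multiplication by a real Lipschitz function $\varphi$ preserves the domain of $D$. If $|d\varphi|\leq1$, differentiating the squared norm in $\tau$ gives
\[
\|e^{A\varphi}e^{i\tau D}F\|\leq e^{CA|\tau|}\|e^{A\varphi}F\|.
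\]
Take for $\varphi$ the distance from the support of $F$ and let $A\to\infty$. We see that $e^{i\tau D}$ enlarges supports by at most $C|\tau|$.

Let $\psi$ be an even Schwartz function with $\psi(0)=1$ and Fourier transform supported in $[-1,1]$. Put $\phi_\eta(\lambda)=\lambda^{-2}(1-\psi(\eta\lambda))$ and
\[
K_\eta=\psi(\eta D),\qquad H_\eta=\db^*\phi_\eta(D).
\]
Even functions of $D$ preserve the degree and commute with $\db$, which gives \eqref{eq:hom}. By the Paley-Wiener theorem, both functions have Fourier transform supported in $[-\eta,\eta]$. This gives the statement on supports.

We now use the local regularity theorem of Kohn and Nirenberg \cite{KN}, which does not require pseudoconvexity. Suppose that a subelliptic estimate of order $\epsilon$ holds in $U$ in the degree of $u\in\operatorname{Dom}\Box$, and that $\chi,\chi'\in\mathcal C^\infty_0(U)$, with $\chi'=1$ near the support of $\chi$. Then, for $l\geq0$,
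\[
\|\chi u\|_{l+\epsilon}\lesssim\|\chi'(1+\Box)u\|_l+\|(1+\Box)u\|_0,
\]
the left hand side being finite when the right hand side is. We iterate this with cutoff functions independent of $\eta$. Since $\|(1+\Box)^jK_\eta F\|\lesssim\eta^{-2j}\|F\|$, we obtain the first estimate in \eqref{eq:homest}. For $u=\phi_\eta(D)F$ we have $\|u\|\lesssim\|F\|$ and $(1+\Box)u=F-K_\eta F+u$. The second estimate follows in the same way.
\end{proof}

The second step is a uniform version of the formal extension of tangential forms in \cite{AH}. Write $\zeta=(\zeta',\zeta'')\in\C^m\times\C^d$, and let $d\zeta$ be the holomorphic volume form.

\begin{lem}\label{lm:alpha}
Let $S_k$ be defined in the unit polydisc by $y=\im\zeta''-h_k(\zeta',\re\zeta'')=0$, where $h_k\to0$ in $\mathcal C^\infty$, and let $\delta_k\to0$ be positive. For large $k$ there are $(0,m)$-forms $\alpha_k$, supported in $|\zeta|<\frac14$, such that
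\begin{enumerate}
\item $\int_{S_k}\alpha_k\wedge d\zeta=1$;
\item each $\mathcal C^l$ norm of $\alpha_k$ is $O(\delta_k^{-1})$;
\item $\db\alpha_k$ vanishes on $S_k$ to an order that tends to infinity with $k$.
\end{enumerate}
\end{lem}
\begin{proof}
Start with $\alpha^0=\chi(\zeta)\,d\bar\zeta_1\wedge\dots\wedge d\bar\zeta_m$, where the cutoff function $\chi$ is normalized to give (1). Let $\mathcal J$ be the ideal of $(0,*)$-forms generated by the $y_a$ and the $\db y_a$. It contains all forms of degree $m+1$, and in particular $\db\alpha^0$.

Choose $(0,1)$ vector fields $\bar N_a$ with $\bar N_ay_b=\delta_{ab}$. Let $\iota$ be contraction with $\sum y_a\bar N_a$, and $E=\db\iota+\iota\db$. The derivation $E$ commutes with $\db$, fixes the $y_a$ and the $\db y_a$, and takes its values in $\mathcal J$. Hence $(E-j)\mathcal J^j\subset\mathcal J^{j+1}$. The forms $\alpha^j=(1-E/j)\alpha^{j-1}$ therefore satisfy
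\[
\db\alpha^j\in\mathcal J^{j+1},\qquad\alpha^j-\alpha^0\in\mathcal J.
\]
So $\db\alpha^j$ vanishes on $S_k$ to order at least $j+1-d$. Also $\alpha^j$ satisfies (1), because $\db y_a\wedge d\zeta=dy_a\wedge d\zeta$. For fixed $j$ these forms are bounded in $\mathcal C^\infty$, uniformly in $k$. Take $\alpha_k=\alpha^{j_k}$, with $j_k\to\infty$ so slowly that its $\mathcal C^{j_k}$ norm is at most $\delta_k^{-1}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:nec}]
\emph{Coordinates.} Over $\K$, choose holomorphic coordinates $(\zeta,z,w)\in\K^{m+d}\times\K^b\times\K$ such that
\[
Y=\{z=0,\ w=0\},\qquad T_0S=\K^m\times\F^d,\qquad dr(0)=d\re w.
\]
Write $S$ as a graph $y=\im\zeta''-h(\zeta',\re\zeta'')=0$ in $Y$. The function $r-R(\zeta)-\re w$ vanishes on $Y$ and has zero differential at $0$. So its absolute value is at most $(|w|+|z|)/10$ near $0$.

We take representatives, divide the coordinates and $r$ by a fixed high power of $t_k$, and pass to a subsequence. We obtain holomorphic charts, defined on neighborhoods in $\C^n$ that shrink to $p$, with values in the unit polydisc $P$. Each derivative of a chart or of its inverse is bounded by a power of $t_k^{-1}$. The graphs $S_k$ are as in Lemma \ref{lm:alpha}. The rescaled defining functions satisfy
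\begin{align}
r_k&\geq t_k^C|y|^N+\re w-(|w|+|z|)/10-e_k&&\text{on $P$,}\label{eq:low}\\
r_k&\leq\re w+|w|/10+e_k&&\text{for $y=0$, $z=0$,}\label{eq:upp}
\end{align}
with $0<e_k=O(t_k^\infty)$. Define $\delta_k$ by $\log\delta_k=-(\log t_k\,\log e_k)^{1/2}$. Then
\[
\delta_k=O(t_k^\infty),\qquad e_k=O(\delta_k^\infty).
\]
From now on we omit the index $k$.

Consider sequences of smooth forms on $\bar\Omega$ supported in $\frac12P$. Following the idea of \cite{Ob}, call such a sequence \emph{tempered} if each $\mathcal C^l$ norm is $O(\delta^{-C_l})$, and \emph{regular} if $C_l$ can be taken independent of $l$. Since every power of $t^{-1}$ is $O(\delta^{-1})$, these notions are the same in the old and in the new coordinates. We write $\equiv$ for equality modulo regular sequences.

Apply Lemma \ref{lm:hom} with $\eta$ a fixed high power of $t$. Then $H=H_\eta$ enlarges supports in $P$ by $o(1)$. By \eqref{eq:homest} and the Sobolev embedding theorem, $H$ preserves both classes, and $K_\eta$ maps tempered sequences to regular ones. Hence, for a tempered $F$ of degree $\geq m$,
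\begin{equation}\label{eq:exact}
\db F\equiv0\quad\Longrightarrow\quad F\equiv\db HF.
\end{equation}

\emph{The peak function.} On $G=\bar\Omega\cap P\cap\{|z|\leq\delta^2\}$, inequality \eqref{eq:low} gives
\begin{equation}\label{eq:G}
t^C|y|^N+\re w-|w|/10\leq\delta^2.
\end{equation}
So $\varpi=1-w/\delta$ satisfies $\re\varpi\geq\frac45-|\varpi|/10$ on $G$. It follows that $f(w)=\exp(-\varpi^{1/2})$ is holomorphic near $G$, and that on $G$
\[
|f^{(l)}(w)|\leq C_l\,\delta^{-l}\exp(-|\varpi|^{1/2}/2).
\]
Let $g=\chi(w)f(w)\alpha(\zeta)$, where $\alpha$ is given by Lemma \ref{lm:alpha}, and $\chi$ is supported in $|w|<\frac14$ and equals $1$ near $0$. Where $|w|\geq\delta^{1/2}$, all derivatives of $f$ are $O(\delta^\infty)$. Where $|w|\leq\delta^{1/2}$, we have $|y|\leq\delta^{1/(3N)}$ by \eqref{eq:G}, so all derivatives of $\db\alpha$ are $O(\delta^\infty)$ by Taylor's formula. Thus $\db g=O(\delta^\infty)$ on $G$, with all derivatives.

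\emph{The Koszul complex.} We use forms with values in $\Lambda^*\C^b$. Let $\kappa$ be contraction with $z$, and let $\pi$ be exterior multiplication by $\bar z/|z|^2$, both acting on the values. Then $\kappa^2=0$, $\kappa$ commutes with $\db$, and $\kappa\pi+\pi\kappa=1$ for $z\neq0$. Let $\Theta_0=\chi_0(z/\delta^2)$, where $\chi_0$ is supported in the unit ball and equals $1$ near $0$; if $b=0$, let $\Theta_0=1$. Put $\Theta_{i+1}=\pi\db\Theta_i$. By induction, $\db\Theta_i=\kappa\Theta_{i+1}$, and $\Theta_{b+1}=0$.

The forms $\Gamma_i=\Theta_i\wedge g$ are supported in $G$, are tempered, and have degree $m+i$. They satisfy $\db\Gamma_i\equiv\kappa\Gamma_{i+1}$. Define
\[
V_{b+1}=0,\qquad V_i=H(\Gamma_i-\kappa V_{i+1})\quad\text{for }i=b,\dots,0.
\]
We claim that $\db V_i\equiv\Gamma_i-\kappa V_{i+1}$. For $i=b$ this is \eqref{eq:exact}. If it holds for $i+1$, then
\[
\db(\Gamma_i-\kappa V_{i+1})\equiv\kappa\Gamma_{i+1}-\kappa(\Gamma_{i+1}-\kappa V_{i+2})=0,
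\]
and \eqref{eq:exact} applies again. In particular,
\[
F=\Gamma_0-\db V_0-\kappa V_1\quad\text{is regular.}
\]

\emph{The contradiction.} For real $w\in[-2\delta,-\delta]$, the manifold $S\times\{0\}\times\{w\}$ lies in $\Omega$, by \eqref{eq:upp}. Integrate $F\wedge d\zeta$ over it. The term $\kappa V_1$ vanishes because $z=0$. The term $\db V_0$ gives zero by Stokes' theorem. Hence
\[
\int_{S\times\{0\}\times\{w\}}F\wedge d\zeta=f(w).
\]
As $F$ is regular, $f^{(l)}(-\delta)=O(\delta^{-C})$, with $C$ independent of $l$. But $f^{(l)}(-\delta)=c_l\delta^{-l}$, and $c_l\neq0$ for infinitely many $l$, since $f$ is not a polynomial. This contradiction proves the theorem.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $\Omega\subset\C^n$ be a bounded domain with smooth boundary $M$, let $p\in M$, and let $1\leq q\leq n-1$. Assume that $(B_q)$ holds at $p$, as it does when $M$ is $q$-convex near $p$. Then the following are equivalent.
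\begin{enumerate}
\item $\Omega$ is subelliptic at $p$ in degree $q$.
\item $\Omega$ is subelliptic at $p$ in all degrees $\geq q$.
\item The tangential type $\tau_q(p)$ is finite.
\item Kohn's algorithm terminates: $1\in\I_q(p)$.
\end{enumerate}
If $M$ is real analytic near $p$, they are also equivalent to
\begin{enumerate}
\item[(5)] Some neighborhood of $p$ in $M$ contains no real analytic complex tangential $CR$ submanifold of $CR$ dimension $\geq q$.
\end{enumerate}
\end{thm}
\begin{proof}
Lemma \ref{lm:up} gives $(1)\Rightarrow(2)$. If $\tau_q(p)=\infty$, then Lemma \ref{lm:eig} and Proposition \ref{pp:pos} provide the hypothesis of Theorem \ref{thm:nec}, with $m\geq q$. Hence $(2)\Rightarrow(3)$. Propositions \ref{pp:ideal} and \ref{pp:suff} give $(3)\Rightarrow(4)\Rightarrow(1)$. If (5) fails, sufficiently small pieces of the submanifolds form a $q$-family with contact of every order, so $(3)\Rightarrow(5)$. Finally, $(5)\Rightarrow(4)$ by Proposition \ref{pp:ideal}.
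\end{proof}

\section{Applications to $q$-convex hypersurfaces}\label{sec:app}
\begin{defn}
Take $p=0$. We say that $M$ \emph{contains a formal variety of dimension $q$} at $p$ if the Taylor series of $r$ lies in the ideal generated by $J$ and $\bar J$, for some ideal $J\subset\C[[z]]$ with $\dim\C[[z]]/J\geq q$.
\end{defn}
Such a variety meets every plane of dimension $n-q+1$ through $p$ in at least a formal curve. So it cannot exist when the $q$-type of D'Angelo \cite{DA} is finite.

\begin{lem}\label{lm:formal}
$M$ contains a formal variety of dimension $q$ at $p$ if and only if some model of $M$ at $p$ contains a complex manifold of dimension $q$.
\end{lem}
\begin{proof}
Given $J$, we may assume it prime, of height $h\leq n-q$. By the Jacobian criterion, there are $f_1,\dots,f_h\in J$, a Jacobian minor $\Delta$ of order $h$, and a series $g$, with $g\Delta\notin J$ and $gJ\subset(f_1,\dots,f_h)$. Choose a formal curve $\gamma$ on which $J$ vanishes and $g\Delta$ does not. Every formal series with complex coefficients converges near $x=\gamma(t)\in\K^n$. By Taylor's formula, the series of $r$ defines the model at $x$. The manifold $\{f_1=\dots=f_h=0\}$ through $x$ lies in this model.

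Conversely, let $Y$ be a complex manifold of dimension $q$ through $x$ in a model. Let $W_N$ be the space of linear combinations of the Taylor coefficients at $x$, of order less than $N$, that annihilate the ideal of $Y$. These spaces increase with $N$ and have dimension $\binom{N-1+q}{q}$. They are stable under the transposes of multiplication by the $z_j-x_j$. Moreover, $(\varphi\otimes\bar\psi)(r)=0$ for $\varphi,\psi\in W_N$.

Choose nested orthonormal bases of the $W_N$, and take the limits of their entries along the ultrafilter. We get complex spaces $W_N^0$, of the same dimensions, having the same properties at $p$. The annihilator $J\subset\C[[z]]$ of $W=\bigcup W_N^0$ is an ideal. If $\mathfrak m$ is the maximal ideal, the colength of $J+\mathfrak m^N$ is at least $\dim W_N^0$. Hence $\dim\C[[z]]/J\geq q$. A functional of finite order annihilating the ideal $(J,\bar J)$ lies in $W\otimes\bar W$, and so annihilates $r$. By Krull's intersection theorem, $r\in(J,\bar J)$.
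\end{proof}

\begin{thm}\label{thm:formal}
Let $\Omega$ be a bounded domain with smooth boundary $M$.
\begin{enumerate}
\item If $\Omega$ is subelliptic at $p$ in all degrees $\geq q$, then $M$ contains no formal variety of dimension $q$ at $p$.
\item Assume \eqref{eq:theta} with some $\vartheta<1$. Then $\Omega$ is subelliptic at $p$ in degree $q$ if and only if $M$ contains no formal variety of dimension $q$ at $p$.
\end{enumerate}
\end{thm}
\begin{proof}
Statement (1) follows from Lemma \ref{lm:formal} and Theorem \ref{thm:nec}, with $S=Y$. Condition \eqref{eq:theta} implies $q$-convexity. So (2) follows from (1), Theorem \ref{thm:main}, Proposition \ref{pp:trace} and Lemma \ref{lm:formal}.
\end{proof}
Statement (1) has no assumption on the Levi form. Statement (2) applies to all pseudoconvex boundaries and, for $q\geq2$, to all $(q-1)$-convex ones.

\begin{cor}
Let $M$ be $q$-convex near $p$ for the Euclidean metric, and let $q\leq m\leq n-1$.
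\begin{enumerate}
\item The $\db$-Neumann problem on the exterior of $\Omega$ is subelliptic at $p$ in degree $n-1-m$ if and only if $\tau_m(p)<\infty$.
\item If also $n-1-m\geq q$, the tangential Cauchy-Riemann complex of $M$ is subelliptic at $p$ in degree $m$ if and only if $\tau_{\min(m,\,n-1-m)}(p)<\infty$.
\end{enumerate}
\end{cor}
\begin{proof}
Khanh \cite[\S1.4]{Kh} proves that, for $m\geq q$, four subelliptic estimates are equivalent: that on $\Omega$ in degree $m$, that on the exterior in degree $n-1-m$, and the microlocal ones for $\db_M$, in degree $m$ at the positive characteristic direction and in degree $n-1-m$ at the negative one. In all other directions $\db_M$ is elliptic. It remains to apply Theorem \ref{thm:main}, noting that $\tau_m(p)$ does not increase with $m$.
\end{proof}

\section{Essentially pseudoconcave submanifolds of $q$-convex boundaries}\label{sec:ex}
We show that the trace free alternative of Proposition \ref{pp:trace} does occur. In this section the metric is Euclidean. Domains are described near $0$ and completed arbitrarily to smooth bounded ones.

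\begin{prop}\label{pp:ex}
Let $S=\{\rho_1=\dots=\rho_d=0\}$ be a generic submanifold of $\C^{n-1}$ through $0$, of $CR$ dimension $q$, all of whose Levi forms are trace free. For large $A$, the domain
\[
\Omega=\Big\{(\zeta,z_n)\ \Big|\ \re z_n+e^{A|\zeta|^2}\sum\rho_j(\zeta)^2<0\Big\}
\]
is $q$-convex near $0$ and is not subelliptic at $0$ in degree $q$.
\end{prop}
\begin{proof}
Let $\varphi=e^{A|\zeta|^2}|\rho|^2$. We work where $A|\zeta|\leq1$, with constants independent of $A$. Projection identifies $T^{1,0}M$ with $\C^{n-1}$, the Levi form with $\partial\db\varphi$, and the metric with $|v|^2+4|\partial\varphi(v)|^2=(1+O(|\rho|^2))|v|^2$. We have
\[
e^{-A|\zeta|^2}\partial\db\varphi(v,\bar v)\geq2\sum|\partial\rho_j(v)|^2+A|\rho|^2|v|^2+\mathcal B(v),
\]
where
\[
\mathcal B(v)=2\sum\rho_j\,\partial\db\rho_j(v,\bar v)+4A\sum\rho_j\re\big(\partial\rho_j(v)\,\overline{\langle v,\zeta\rangle}\big).
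\]
The form $\mathcal B$ is $O(|\rho|)$. By hypothesis, its trace on the $q$-plane $E=\bigcap\ker\partial\rho_j$ is $O(|\rho|^2)$. So, on a $q$-plane at distance $a$ from $E$, the trace of the right hand side is at least
\[
ca^2+cA|\rho|^2-Ca|\rho|-C|\rho|^2.
\]
This is nonnegative for large $A$. Along $S\times\{0\}$ we have $r=0$ and $\partial r=\frac12dz_n$. Hence this submanifold is complex tangential, $\tau_q(0)=\infty$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{thm}\label{thm:ex}
There is a domain in $\C^4$ whose boundary is real analytic and $2$-convex near $0$, contains no complex curve through $0$, even formally, and which is not subelliptic at $0$ in degree $2$.
\end{thm}
\begin{proof}
The hypersurface $S=\{\im\zeta_3=\psi(\zeta_1,\zeta_2)\}$ of $\C^3$ has a trace free Levi form exactly when
\[
\psi_{1\bar1}+\psi_{2\bar2}=\frac{\sum_{j,k}\psi_{j\bar k}\,\psi_{\bar j}\,\psi_k}{\frac14+|\psi_1|^2+|\psi_2|^2}.
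\]
Put $P_2=|\zeta_1|^2-|\zeta_2|^2$ and $P_4=2|\zeta_1|^4-4|\zeta_1\zeta_2|^2$. For $\psi=P_2+P_4$, both sides equal $4P_2+O(|\zeta|^4)$. Apply the Cauchy-Kowalevski theorem, with the Cauchy data of this polynomial on $\re\zeta_1=0$. We get an analytic solution $\psi=P_2+P_4+O(|\zeta|^5)$. Then $S$ is essentially pseudoconcave in the sense of \cite{HN}. Let $\Omega$ be the domain of Proposition \ref{pp:ex}. It remains to exclude formal curves.

Let $\gamma(\tau)$ be a nonconstant formal curve in $M$ through $0$, so that $\re\gamma_4+\varphi\circ\gamma=0$. If $\varphi\circ\gamma$ were not zero, its lowest homogeneous term would be nonnegative and harmonic, which is impossible. Hence $\gamma_4=0$ and $\gamma$ lies in $S$. Thus
\[
\gamma'=(\gamma_1,\gamma_2)=a\tau^\mu+\cdots,\qquad a\neq0,
\]
and $\psi\circ\gamma'=\im\gamma_3$ has no term $\tau^j\bar\tau^l$ with $j,l\geq1$.

The coefficient of $|\tau|^{2\mu}$ gives $P_2(a)=0$. Choose linear coordinates $(u,v)$ in which $P_2=2\re(u\bar v)$ and $a=(1,0)$. For $0<j<4\mu$, the coefficient of $\tau^j\bar\tau^\mu$ in $\psi\circ\gamma'$ equals that of $\tau^j$ in $v\circ\gamma'$. So $v\circ\gamma'=O(\tau^{4\mu})$. The coefficient of $|\tau|^{4\mu}$ is then $P_4(a)$. In the original coordinates $|a_1|=|a_2|\neq0$, and therefore $P_4(a)=-2|a_1|^4\neq0$. This is a contradiction.
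\end{proof}

\begin{rmk}
Being real analytic and free of complex curves through $0$, this boundary has finite D'Angelo type at $0$ (see \cite{DA}). It contradicts Theorems 1.1 and 1.4 of \cite{PZ}, in the numbering of the arXiv version. Replacing $S$ by $S\times\C^{q-2}$, we obtain a boundary whose formal curves through $0$ all lie in $\C^{q-2}$. Hence, for every $q\geq2$, Theorem \ref{thm:formal}(2) is false for $\vartheta=1$.
\end{rmk}

\end{document}
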